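# KPZ exponents for one-dimensional conservative particle systems with product invariant measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a finite-range conservative particle system on $\mathbb Z$ with an i.i.d. invariant measure, a polynomial local Poincaré inequality, and a flux with nonzero second derivative. We prove that the variance of the current across the characteristic is $t^{2/3}$, and that the diffusivity is $t^{1/3}$, up to powers of $\log t$ and for all large $t$. We assume neither integrability, attractivity, nearest-neighbour jumps nor weak asymmetry. For exclusion processes with speed change this establishes the exponent conjectured by Quastel and Valkó, who had placed it between $1/4$ and $1/2$. The result also covers zero range and bricklayers' processes with general monotone rates.

## 1. Introduction

### 1.1 The result

Let $\mu$ be a probability measure on $\mathbb Z$ with mean $\rho$. Assume that its support is an interval with at least two points, and that $M(\theta)=\sum_m e^{\theta m}\mu(m)$ is finite near $0$. For $a$ near $\rho$, let $\mu_a$ be the exponential tilt of $\mu$ with mean $a$. Write $\theta(a)$ for its parameter and $\chi(a)=1/\theta'(a)$ for its variance. Expectation under the product of the $\mu_a$ is $E_a$, and $E=E_\rho$.

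Fix a finite set of *moves* $b=(b_0,\dots,b_r)\in\mathbb Z^{r+1}$ with $\sum_i b_i=0$. The move $b$ at $x$ adds $b_i$ to $\eta_{x+i}$, and its *window* is $[x,x+r]$. It occurs at rate $c_{b,x}(\eta)=c_b(\eta_x,\dots,\eta_{x+r})$, which vanishes if the move would leave the support of $\mu$. Let $\nabla_{b,x}u$ be the resulting increment of a function $u$, and put
$$Lu=\sum_{x,b}c_{b,x}\nabla_{b,x}u,\qquad \mathcal E_x(u)=\sum_bE[c_{b,x}(\nabla_{b,x}u)^2].$$
For an interval $B$, let $\mathcal G_B$ be the σ-field generated by $\sum_{x\in B}\eta_x$ and the configuration outside $B$. We assume:

* **(H1)** Each $c_b$ has finite moments of all orders.
* **(H2)** The measure $\mu^{\otimes N}$ is invariant on every sufficiently large ring $\mathbb Z/N\mathbb Z$.
* **(H3)** There are $c,C>0$ such that, for every interval $B$ of large length $\ell$ in a ring of size at least $4\ell$, and every bounded $u$,
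$$E\big(u-E[u\mid\mathcal G_B]\big)^2\le \ell^C\sum_{\operatorname{dist}(x,B)\le \ell}\mathcal E_x(u)+e^{-c\ell}\|u\|_\infty^2 .$$

Hypothesis (H3) is a weak quantitative form of the requirement that mass is the only conserved quantity.

The flux is $j(a)=\sum_b(\sum_i ib_i)E_ac_b$, and the characteristic speed is $V=j'(\rho)$. Heights are defined by $h_0(0)=0$ and $h_{x-1}-h_x=\eta_x$, with $h_x$ increasing by the signed mass that crosses the bond $(x,x+1)$. For the stationary process on $\mathbb Z$, set
$$S(x,t)=\operatorname{Cov}(\eta_x(t),\eta_0(0)),\qquad D(t)=\frac1{\chi(\rho)t}\sum_x(x-Vt)^2S(x,t).$$

**Theorem 1.** *Assume (H1)–(H3) and $j''(\rho)\ne0$. There is $C<\infty$ such that, for all large $t$,*
$$\frac{t^{2/3}}{(\log t)^{C}}\le \operatorname{Var}h_{\lfloor Vt\rfloor}(t)\le t^{2/3}(\log t)^C,\qquad \frac{t^{1/3}}{(\log t)^{C}}\le D(t)\le t^{1/3}(\log t)^C .$$

**Corollary 2.** *These bounds hold for the following systems.*

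1. *Exclusion processes with speed change whose rates are local, preserve Bernoulli measures and are coercive, at every density with $j''(\rho)\neq0$. Coercive means that, for all $y$ in a set generating $\mathbb Z$, the rates of a particle–hole exchange at distance $y$ and of its reverse have positive sum.*
2. *Zero range processes whose rate $g$ is nondecreasing, not linear and of at most exponential growth, with $g(0)=0<g(1)$, at all densities outside a discrete set. The jump kernel is assumed to have nonzero drift and a finite support generating $\mathbb Z$.*
3. *Bricklayers' processes, at all densities outside a discrete set. Here a unit moves from $x$ to $x+1$ at rate $g(\eta_x)+g(-\eta_{x+1})$, where $g>0$ is nondecreasing, nonconstant, of at most exponential growth, and $g(m)g(1-m)=1$.*

The theorem identifies the exponents. It does not remove the logarithms, give a limit law, or treat non-product invariant measures.

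### 1.2 Previous results

These exponents were predicted by van Beijeren, Kutner and Spohn [vBKS] and by Kardar, Parisi and Zhang [KPZ]. Limit laws are known for integrable models such as stationary TASEP [FS]. Without exact formulas, the best results I know of are the following.

* Balázs and Seppäläinen [BS2] proved both orders, up to constants, for nearest-neighbour ASEP.
* Quastel and Valkó [QV1, QV2] obtained the order of $D$ for finite-range exclusion *without* speed change, in the sense of Laplace transforms.
* Balázs, Komjáthy and Seppäläinen [BKS1, BKS2] proved both orders for attractive nearest-neighbour models with a coupling property called microscopic concavity. Besides ASEP, they verified it for totally asymmetric zero range processes with concave rates whose increments decay geometrically, and for the exponential bricklayers' process. General concave rates were left open. Landon, Noack and Sosoe [LNS] treated a class of interacting diffusions.
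* For the class in Corollary 2(1), Quastel and Valkó [QV3], extending [LQSY], proved
$$c\lambda^{-1/4}\le\lambda^2\int_0^\infty e^{-\lambda t}\,tD(t)\,dt\le C\lambda^{-1/2},$$
and stated $\lambda^{-1/3}$ as the expected order.

Theorem 1 closes this last gap up to logarithms, pointwise in time. It also replaces microscopic concavity by the macroscopic condition $j''(\rho)\neq0$.

### 1.3 Method

The starting point is the idea of Balázs, Rassoul-Agha, Seppäläinen and Sethuraman [BRSS]. They control an attractive deposition process by trapping it between stationary product-measure processes, and they localize it by bounding chains of jumps.

Our system need not be attractive. However, sums over blocks of length $R\asymp\log t$ have a smooth, log-concave law in their typical range. We build a deposition process for these sums that is attractive and convex in that range, and that has the same local probability balance as the original system (Section 3). The balance condition makes the fluctuations of the two processes comparable (Section 4).

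The trapping argument of [BRSS] then does two jobs (Section 5). It keeps the block process in the range where its rates are well behaved. It also controls a second class particle in any trapped environment, which gives both the upper and the lower bounds.

Comparison of generators through a sector estimate goes back to [S, QV1] and, in the time domain, to [QS]. Section 5 adapts the identities of [BS1] and the second class particle method of [CG, BS2, BKS1]. We prove the versions we need.

## 2. Locality and conventions

As in [BRSS], attach to each $(b,x)$ a unit Poisson process on $\mathbb R_+^2$. At a point $(s,y)$, perform the move if its *mark* $y$ is at most $c_{b,x}(\eta(s-))$. A *stationary version* is an adapted process that follows this rule and has the product law at each time.

**Lemma 3.** *Let $t\geq1$ and $\ell\ge t^2$. Suppose two stationary versions, on $\mathbb Z$ or on rings, share their initial values and clocks in $[-\ell,\ell]$. Then they make the same moves in $[-\ell/2,\ell/2]$ up to time $t$, except with probability $O(\ell^{-\gamma})$ for every $\gamma$.*

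*Proof.* The expected number of performed moves in $[-\ell,\ell]\times[0,t]$ with mark above $\ell^{1/4}$ is at most $C\ell t\sum_bE[c_b;c_b>\ell^{1/4}]=O(\ell^{-\gamma})$.

Suppose there are none. A disagreement in $[-\ell/2,\ell/2]$ can then be traced back to the boundary. This gives a time-ordered chain of $m=\lfloor c\ell\rfloor$ clock points with marks at most $\ell^{1/4}$, in which consecutive windows overlap. Such a chain exists with probability at most $C\ell(Ct\ell^{1/4})^m/m!$. ∎

By Borel–Cantelli, the ring processes converge locally to a stationary version on $\mathbb Z$, and the lemma shows that this version is unique.

By (H1), stationarity and the Burkholder inequality, the moments of currents grow at most polynomially in $t$. Resampling the data outside an interval, the lemma therefore shows that distant occupation variables and currents have superpolynomially small covariances. In particular, on $\mathbb Z$ and on rings,
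$$|S(x,t)|\le C_\gamma|x|^{-\gamma}\qquad(|x|\ge4t^2).\tag{1}$$
The same covariance estimates hold for bounded rates and a product initial law, without stationarity.

Reflecting space if necessary, we assume from now on that $j''(\rho)>0$. For large $t$, put
$$R=\lceil A\log t\rceil,\qquad n=2\lceil t^6\rceil,\qquad N=nR,\qquad T=t/R.$$
We use the following conventions.

* Constants $c,C$ depend only on the model, and not on $A$ or $t$.
* $K$ denotes a factor of the form $R^C$, which may change from line to line.
* A quantity is *negligible*, written $\mathfrak e$, if it is $O(t^Ce^{-cR})$.

The constant $A$ is chosen last, so that the finitely many negligible bounds below are at most $t^{-10}$. All variables we use have polynomially bounded moments. By Cauchy–Schwarz, negligible events therefore contribute negligibly to their means and covariances.

We work on $\mathbb Z/N\mathbb Z$. Block $k$ is $\{(k-1)R+1,\dots,kR\}$, and $\omega_k$ is its total mass. Under $E_a$, the $\omega_k$ are i.i.d. with law $\nu_a=\mu_a^{*R}$. Write $\nu=\nu_\rho$.

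## 3. The block process

### 3.1 Symbols

A *symbol* is a holomorphic function of $(\theta,\theta')$ near $(0,0)$ that is real for real arguments. We also regard it as a function of the corresponding densities $(a,a')$. The derivatives $\partial_1,\partial_2$ refer to $a,a'$. Put $z=e^{\theta'-\theta}$.

Let $\mathcal C$ be the finite set of moves, with their positions, whose windows contain both sites $0$ and $1$. For $b\in\mathcal C$, write $c_b$ for its rate and $J_b$ for the mass it carries across $(0,1)$. Let $\mathsf C_b(\theta,\theta')$ be the mean of $c_b$ under the product measure tilted by $\theta$ at sites $\le0$ and by $\theta'$ at sites $\ge1$. By (H1) this is a symbol, which we call the symbol of $c_b$. Define
$$\Gamma=\sum_{b\in\mathcal C}(z^{J_b}-1)\,\mathsf C_b .$$
On the diagonal $a=a'$ we have $\sum_{b\in\mathcal C} J_b\mathsf C_b=j(a)$.

**Lemma 4.** *There are an integer $\delta\ge1$ and symbols $\mathsf P,\mathsf Q$ such that*
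$$(z^\delta-1)\mathsf P+(z^{-\delta}-1)\mathsf Q+(z-1)=\Gamma.\tag{2}$$
*At $(\rho,\rho)$ both symbols are positive, and each $F\in\{\mathsf P,-\mathsf Q\}$ satisfies $\partial_1F>0>\partial_2F$ and $\partial_i\partial_kF>0$ for all $i,k\in\{1,2\}$.*

*Proof.* Choose an integer $\delta>|\chi'(\rho)|$. The function $\mathsf A=(\Gamma-(z-1))/(z^\delta-1)$ is a symbol, equal to $(j(a)-1)/\delta$ on the diagonal. Equation (2) says that $\mathsf P=z^{-\delta}\mathsf Q+\mathsf A$, so only $\mathsf Q$ has to be chosen.

For a large constant $\Lambda$, put
$$\mathsf G=\Lambda(a-a')+\frac{j(\frac{a+a'}2)-1}{\delta},\qquad \mathsf Q_0=\frac{\mathsf G-\mathsf A}{z^{-\delta}-1}.$$
The numerator of $\mathsf Q_0$ vanishes on the diagonal, so $\mathsf Q_0$ is a symbol. Let $\mathsf Q$ be its first-order Taylor polynomial in $(a,a')$ at $(\rho,\rho)$, minus $\frac\gamma2(a+a'-2\rho)^2$, where $\gamma=j''(\rho)/(8\delta)$. Then
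$$\mathsf P-\mathsf Q=\mathsf G+(\mathsf Q-\mathsf Q_0)(z^{-\delta}-1),$$
and the last term vanishes to third order at $(\rho,\rho)$. At that point all second derivatives of $\mathsf G$ equal $2\gamma$ and all those of $\mathsf Q$ equal $-\gamma$. Hence all those of $\mathsf P$ equal $\gamma$.

The coefficient of $\Lambda$ in $\mathsf Q_0$ is
$$\frac{a-a'}{e^{\delta(\theta(a)-\theta(a'))}-1}=\frac1\delta\chi\Big(\frac{a+a'}2\Big)-\frac{a-a'}2+O((a-a')^2).$$
Thus, up to terms independent of $\Lambda$, both $\mathsf P$ and $\mathsf Q$ take the value $\Lambda\chi(\rho)/\delta$ at $(\rho,\rho)$. Their gradients are respectively
$$\tfrac\Lambda2\big(\tfrac{\chi'(\rho)}\delta+1,\ \tfrac{\chi'(\rho)}\delta-1\big)\quad\text{and}\quad\tfrac\Lambda2\big(\tfrac{\chi'(\rho)}\delta-1,\ \tfrac{\chi'(\rho)}\delta+1\big).$$
All the required signs hold for large $\Lambda$. ∎

### 3.2 From symbols to rates

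We use only finitely many symbols. Fix $s_0>0$ small enough for all of them, and define
$$\langle F\rangle(m,m')=\frac1{(2\pi)^2}\iint_{[-s_0,s_0]^2}F(is,is')M(is)^RM(is')^Re^{-ims-im's'}\,ds\,ds',$$
where $F$ is written in the variables $(\theta,\theta')$. Directly from the definition,
$$\langle F\rangle(m+J,m'-J)=\langle z^JF\rangle(m,m').\tag{3}$$
There is $c_0>0$ with $|M(is)|\le e^{-c_0}$ for $s_0\le|s|\le\pi$. Let $\phi$ be one of the functions $1,c_b,c_b^2$, and let $\Phi$ be its symbol. Since $\phi$ depends on boundedly many sites, Fourier inversion gives
$$E[\phi;\ \omega_0=m,\ \omega_1=m']=\langle\Phi\rangle(m,m')+O(e^{-c_0R}).\tag{4}$$

**Lemma 5.** *If $\kappa>0$ is small enough, then for $m,m'$ within $3\kappa R$ of $\rho R$ we have $\nu(m)\nu(m')\ge e^{-c_0R/2}$ and*
$$\frac{\langle F\rangle(m,m')}{\nu(m)\nu(m')}=F_R\Big(\frac mR,\frac{m'}R\Big)+O(e^{-cR}),$$
*where $F_R\to F$ in $C^2$, in the density variables, as $R\to\infty$.*

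*Proof.* Put $a=m/R$ and $a'=m'/R$. Move the two vertical contours to real parts $\theta(a)$ and $\theta(a')$.

On the horizontal connecting segments, $|M(w)e^{-aw}|\le e^{-c_0+C\kappa}$. On the whole contour this quantity is at most $e^{C\kappa}$, and at $w=\theta(a)$ it is at least $e^{-C\kappa}$. For small $\kappa$, the horizontal segments are therefore exponentially small relative to the saddle point value.

Write
$$\log M(\theta(a)+is)-\log M(\theta(a))-isa=-s^2\varphi(a,s).$$
Here $\varphi$ is smooth, $\varphi(a,0)=\chi(a)/2$, and $\operatorname{Re}\varphi\ge c$ for $|s|\le s_0$. Substitute $s=u/\sqrt R$ and remove the saddle point prefactor, which does not depend on $F$. The vertical integral becomes
$$\iint_{|u|,|u'|\le s_0\sqrt R}F\Big(\theta(a)+\tfrac{iu}{\sqrt R},\theta(a')+\tfrac{iu'}{\sqrt R}\Big)e^{-u^2\varphi(a,u/\sqrt R)-u'^2\varphi(a',u'/\sqrt R)}\,du\,du'.$$
The integrand and its first two derivatives in $(a,a')$ are bounded by a polynomial times a Gaussian. So the integral converges in $C^2$ to $2\pi F/\sqrt{\chi(a)\chi(a')}$. Divide by the case $F=1$ and use (4). ∎

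Define
$$p=\frac{\langle\mathsf P\rangle}{\nu\otimes\nu},\qquad q=\frac{\langle\mathsf Q\rangle}{\nu\otimes\nu},\qquad I=\{m:|m-\rho R|\le2\kappa R\}.$$
The **block process** lives on $\mathbb Z/n\mathbb Z$. When $\omega_k,\omega_{k+1}\in I$, it makes three kinds of transition at the bond $(k,k+1)$:

* mass $\delta$ moves right at rate $p(\omega_k,\omega_{k+1})$;
* mass $\delta$ moves left at rate $q(\omega_k,\omega_{k+1})$;
* mass $1$ moves right at rate $1$.

Otherwise the bond is inactive. Call the generator $L'=\sum_kL'_k$.

For $F\in\{p,-q\}$, put
$$F^+(m,m')=F(m,m')-F(m-\delta,m'),\qquad F^-(m,m')=F(m,m'-\delta)-F(m,m').$$
For small $\kappa$ and large $R$, Lemmas 4 and 5 give, on $I^2$ and within bounded distance of it,
$$c\le p,q\le C,\qquad c/R\le F^\pm\le C/R.\tag{5}$$
These constants remain valid if $\kappa$ is decreased. All second differences of $F$ with step $\delta$ are at least $c/R^2$. Hence, with $\beta=c/R$:

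> **(C)** Increasing either argument by $\delta$ multiplies $F^+$ by at least $e^\beta$, and multiplies $F^-$ by at most $e^{-\beta}$.

Lemma 5 for the symbol $e^\theta$ also shows that $\nu(m-1)/\nu(m)$ is increasing on $I$ and bounded away from $0$ and $\infty$. In particular, every $\nu_a$ is log-concave on $I$.

### 3.3 Matching the two generators

Let $L_k$ be the part of $L$ consisting of the moves whose windows meet both blocks $k$ and $k+1$. For a function $v$ of the block sums, $Lv=\sum_kL_kv$. Let $\mathcal G_k=\mathcal G_B$, where $B$ is the union of these two blocks.

**Lemma 6.** *Let $|a-\rho|\le\kappa$. For every bounded function $v$ of the block sums and every bounded $\mathcal G_k$-measurable $\psi$,*
$$|E_a[\psi\,(L_k-L_k')v]|\le\mathfrak e\,\|\psi\|_\infty\|v\|_\infty .$$

*Proof.* Condition on the configuration outside the two blocks. Neither $L_k$ nor $L'_k$ changes $\psi$, so we may absorb $\psi$ into $v$.

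First take $a=\rho$. The coefficient of $v(m,m')$ in $E[L_kv]$ is the probability flow into $(m,m')$ minus the flow out of it. By (3) and (4), it equals $\langle\Gamma\rangle(m,m')+O(e^{-c_0R})$. If $m,m'\in I$ are more than $\delta$ from the ends of $I$, then (2) shows that the coefficient in $E[L_k'v]$ has the same form.

Passing to $E_a$ multiplies both coefficients by $e^{\theta(a)(m+m')}M(\theta(a))^{-2R}\le e^{C\kappa^2R}$. For small $\kappa$, their difference remains negligible.

The remaining pairs $(m,m')$ involve only configurations in which one of the two block sums differs from $\rho R$ by more than $3\kappa R/2$. Their total contribution is negligible by the Chernoff bound, (H1) and Hölder's inequality. ∎

Since mass is conserved, (H2) holds for $\mu_a$ as well. Summing Lemma 6 over $k$ gives $|E_aL'v|\le\mathfrak e\|v\|_\infty$. This has three consequences for the block process started from $\nu_a^{\otimes n}$, when $|a-\rho|\le\kappa$.

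* Its law at each time $s\le t$ is within $\mathfrak e$ of $\nu_a^{\otimes n}$ in total variation.
* It stays in $I^n$ throughout $[0,t]$, outside a negligible event. Indeed, a coordinate that leaves $I$ never changes again.
* Its mean current is $j(a)+\mathfrak e$. To see this, apply Lemma 6 to a truncation of $v=\omega_{k+1}$.

Its heights $h^a$, defined as in Section 1, therefore satisfy
$$Eh^a_k(t)=R\,(Tj(a)-ka)+\mathfrak e\qquad(|k|\le n).\tag{6}$$

## 4. Comparison of fluctuations

**Proposition 7.** *Let $f_0,f_1$ be functions of the block sums, bounded by $t^C$. Let*
$$\mathcal V=E\big(f_1(\omega(t))-f_0(\omega(0))\big)^2$$
*for the original stationary process, and let $\mathcal V'$ be the same quantity for the block process started from $\nu^{\otimes n}$. Then $\mathcal V\le K\mathcal V'+\mathfrak e$ and $\mathcal V'\le K\mathcal V+\mathfrak e$.*

*Proof.* Let $\mathcal E'_k(v)$ be the $\nu^{\otimes n}$-mean of rate times squared increment of $v$, summed over the three transitions of $L_k'$. Put $\mathcal E'=\sum_k\mathcal E_k'$ and $\mathcal E=\sum_x\mathcal E_x$.

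*Step 1: a sector estimate.* Let $u(\eta)$ and $v(\omega)$ be bounded by $t^C$. The block rates are bounded, so $E(L_k'v)^2\le C\mathcal E_k'(v)$.

By (4) and Lemma 5, each move in $L_k$ satisfies $E[c_b^2\mid\omega]\le C$ when $\omega_k,\omega_{k+1}\in I$. Its increment of $v$ is a sum of boundedly many increments along unit transfers. The ratios $\nu(m\pm1)/\nu(m)$ are bounded on $I$, and unit transfers have rate one in $L'_k$. Discarding the negligible event that one of the two sums is outside $I$ or near its ends, we get $E(L_kv)^2\le C\mathcal E_k'(v)+\mathfrak e$.

By Lemma 6,
$$E[u(L_k-L'_k)v]=E\big[(u-E[u\mid\mathcal G_k])(L_k-L'_k)v\big]+\mathfrak e .$$
Apply Cauchy–Schwarz and (H3) with $\ell=2R$, and sum over $k$. Each $\mathcal E_x$ occurs boundedly many times, so
$$|E[u(L-L')v]|\le K(\mathcal E(u)+\mathfrak e)^{1/2}(\mathcal E'(v)+\mathfrak e)^{1/2}+\mathfrak e.\tag{7}$$

*Step 2: interpolation.* Put $v_s=e^{(t-s)L'}f_1$. For the original process, put $u_s(\eta)=E[f_0(\omega(0))\mid\eta(s)=\eta]$. Dynkin's formula gives
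$$\frac d{ds}E[f_0(\omega(0))v_s(\omega(s))]=E[u_s(L-L')v_s].$$
The second moments of $f_0(\omega(0))$ and of $f_1(\omega(t))$ agree for the two processes up to $\mathfrak e$. Hence
$$\mathcal V'-\mathcal V=2\int_0^tE[u_s(L-L')v_s]\,ds+\mathfrak e.\tag{8}$$

The function $u_s$ evolves by the adjoint semigroup, which has the same Dirichlet form. Since conditional expectation is the best $L^2$ predictor,
$$\int_0^t\mathcal E(u_s)\,ds=\|u_0\|_2^2-\|u_t\|_2^2=E\big(f_0(\omega(0))-u_t(\eta(t))\big)^2\le\mathcal V.$$
Along the block process, $v_s(\omega(s))$ is a martingale. Its expected quadratic variation is $E(f_1(\omega(t))-v_0(\omega(0)))^2\le\mathcal V'$. By approximate stationarity, $\int_0^t\mathcal E'(v_s)\,ds\le\mathcal V'+\mathfrak e$.

Now (7) and (8) give $|\mathcal V-\mathcal V'|\le K(\mathcal V+\mathfrak e)^{1/2}(\mathcal V'+\mathfrak e)^{1/2}+\mathfrak e$. Both claims follow from the arithmetic–geometric mean inequality. ∎

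## 5. Fluctuations of the block process

In this section all processes are block processes, viewed as $n$-periodic on $\mathbb Z$. Put $x_a=Tj'(a)$. For $-n/2<k\le n/2$, let $S_a(k)=\operatorname{Cov}(\omega_k(t),\omega_0(0))$ under the initial law $\nu_a^{\otimes n}$.

**Proposition 8.** *We have*
$$K^{-1}T^{2/3}\le\operatorname{Var}h^\rho_{\lfloor x_\rho\rfloor}(t)\le KT^{2/3},\qquad K^{-1}T^{4/3}\le\sum_k(k-x_\rho)^2S_\rho(k)\le KT^{4/3}.$$

### 5.1 Trapping between stationary processes

Write $\xi\preceq\xi'$ if every $\xi'_k-\xi_k$ is a nonnegative multiple of $\delta$. We then say that there are $(\xi'_k-\xi_k)/\delta$ *discrepancies* at $k$.

Let $\xi^0\preceq\dots\preceq\xi^l$ lie in $I^n$. For a bond $(k,k+1)$, for $F\in\{p,-q\}$ and for $1\le i\le l$, put
$$\lambda_i^+=F(\xi^i_k,\xi^i_{k+1})-F(\xi^{i-1}_k,\xi^i_{k+1}),\qquad \lambda_i^-=F(\xi^{i-1}_k,\xi^{i-1}_{k+1})-F(\xi^{i-1}_k,\xi^i_{k+1}).$$
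The *ordered coupling* has the following transitions at this bond.

| Rate | $F=p$: mass $\delta$ moves right in | $F=-q$: mass $\delta$ moves left in |
|---|---|---|
| $\lambda_i^+$ | $\xi^i,\dots,\xi^l$ | $\xi^0,\dots,\xi^{i-1}$ |
| $\lambda_i^-$ | $\xi^0,\dots,\xi^{i-1}$ | $\xi^i,\dots,\xi^l$ |

In addition, all processes move $\delta$ to the right together at rate $p(\xi^0_k,\xi^0_{k+1})-\sum_i\lambda_i^-$, computed with $F=p$. They move $\delta$ to the left together at rate $q(\xi^0_k,\xi^0_{k+1})-\sum_i\lambda_i^+$, computed with $F=-q$. They make all unit moves together.

By (5), $\lambda_i^\pm\ge0$ and $\sum_i\lambda_i^\pm\le C\kappa$. So all the rates are nonnegative for small $\kappa$. The marginal rates are correct because $\lambda_i^+-\lambda_i^-$ is the difference between the values of $F$ in $\xi^i$ and $\xi^{i-1}$.

A $\lambda_i^+$ transition moves one discrepancy between $\xi^{i-1}$ and $\xi^i$ to the right, and a $\lambda_i^-$ transition moves one to the left. The rate vanishes if there is no discrepancy to move, so the order is preserved. If some process leaves $I^n$, we let the processes continue independently.

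To couple initial data, take independent uniform variables $Z_k\in\mathbb Z/\delta\mathbb Z$ and $U_k\in[0,1]$, for $k\in\mathbb Z/n\mathbb Z$. For $|a-\rho|\le\kappa$, let $\omega^a_k$ be the $U_k$-quantile of $\nu_a$ conditioned on
$$\{m\equiv Z_k\bmod\delta,\ \ |m-aR|\le\kappa R/8\}.$$
Likelihood ratio ordering gives $\omega^a\preceq\omega^{a'}$ for $a\le a'$.

The characteristic function of $\nu_a$ and its derivative are negligible at $2\pi l/\delta$ for $0<l<\delta$. So each residue class has probability $1/\delta+\mathfrak e$ and conditional mean $Ra+\mathfrak e$. It follows that the law of $\omega^a$ is within $\mathfrak e$ of $\nu_a^{\otimes n}$, and that
$$E[\omega_k^a\mid Z_k]=Ra+\mathfrak e.\tag{9}$$

Call a random initial configuration $\zeta$ *admissible* if $\zeta_k\equiv Z_k \bmod \delta$ and $|\zeta_k-\rho R|\le3\kappa R/4$ for all $k$. This is the analogue of the "good measures" of [BRSS]. We use two facts.

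**(T1)** *A process with admissible initial state stays in $I^n$ up to time $t$, outside a negligible event.*

Indeed, $\omega^{\rho-\kappa}\preceq\zeta\preceq\omega^{\rho+\kappa}$. The two outer processes stay in $I^n$ by Section 3.3, and the ordered coupling traps $\zeta$ between them.

**(T2)** *If two admissible initial states differ at one site per period, the processes can be coupled so that their heights $h_k(t)$, $|k|\le n$, differ by at most $CR$ in $L^2$.*

Indeed, the two states are ordered. There are at most $CR$ discrepancies per period, with total jump rate at most $C$. Outside a negligible event they make fewer than $n/4$ jumps, and then each changes a given height by a bounded amount.

### 5.2 One second class particle

Let $e_y$ be the indicator of $y+n\mathbb Z$, and suppose that $\zeta$ and $\zeta-\delta e_0$ are admissible. Let $X(s)\in\mathbb Z$ be the position, in their ordered coupling, of the discrepancy started at $0$. We stop it if the coupling ends. Write $X=X(t)$, and write $X^a$ when $\zeta=\omega^a$.

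For each $F\in\{p,-q\}$, the particle crosses $(k,k+1)$ to the right at rate $F^+(\zeta_k,\zeta_{k+1})$ and to the left at rate $F^-(\zeta_k,\zeta_{k+1})$. By (5), its number of jumps is dominated by a Poisson variable of mean $CT$. So there is $C_0$ such that, for all $|a-\rho|\le\kappa$,
$$P(|X-x_a|\ge u)\le e^{-cu}\qquad(u\ge C_0T).\tag{10}$$

**Lemma 9.** *For $|a-\rho|\le\kappa/2$ there is a function $\sigma_a$ with $0\le\sigma_a\le K$ such that*
$$S_a(k)=E[\sigma_a(\omega_0^a);X^a=k]+\mathfrak e.$$
*Moreover, for $|y|\le t^2$,*
$$\operatorname{Var}h^a_y(t)=\sum_k|k-y|S_a(k)+o(1).$$

*Proof.* Let $\pi$ be the law of $\omega^a_0$. For $m$ in its support, let $\bar m$ be the $\pi$-mean of the residue class of $m$, and put
$$\sigma_a(m)=\frac\delta{\pi(m)}\sum_{i\ge0}\pi(m+i\delta)(m+i\delta-\bar m)\ge0.$$
The sum also equals minus the corresponding sum over $i<0$. By log-concavity, in one of these two sums all the weights are at most $\pi(m)$. Hence $\sigma_a\le CR^2$.

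Let $G(m)$ be the mean of $\omega_k(t)$ given $\omega_0^a=m$. By (9) and summation by parts,
$$S_a(k)=\delta^{-1}\sum_m\pi(m)\sigma_a(m)\big(G(m)-G(m-\delta)\big)+\mathfrak e.$$
The ordered coupling, (T1) and (10) now give the first claim.

For the second claim, take
$$f_0=\sum_{k=1}^{n/2}\omega_k,\qquad f_1=\sum_{k=y+1}^{y+n/2}\omega_k.\tag{11}$$
Then $f_1(\omega(t))-f_0(\omega(0))$ is $h_y(t)$ minus its translate $h_{y+n/2}(t)-h_{n/2}(0)$. By Section 2, its second moment is $2\operatorname{Var}h_y(t)+o(1)$.

On the other hand, conservation gives $\sum_kS_a(k)=R\chi(a)$. With $\operatorname{dist}$ the distance on the ring, the same second moment is
$$nR\chi(a)-2\sum_kS_a(k)\big(\tfrac n2-\operatorname{dist}(k,y)\big)+\mathfrak e=2\sum_k\operatorname{dist}(k,y)S_a(k)+\mathfrak e.$$
Since $S_a(k)$ is negligible for $|k|>n/4$, we may replace $\operatorname{dist}(k,y)$ by $|k-y|$. ∎

Put $\Psi(a)=E|X^a-x_a|$. Lemma 9 gives
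$$\operatorname{Var}h_y^a(t)\le K(\Psi(a)+|y-x_a|+1).\tag{12}$$

The next lemma is where the convexity (C) is used.

**Lemma 10.** *Let $\xi,\xi'$ be admissible, with $\xi_0=\xi'_0$, and put $Y_k=(h^\xi_k-h^{\xi'}_k)/\delta$. For a suitable coupling of these two processes:*

1. *if $\xi\preceq\xi'\preceq\zeta$, then $P(X\le k)\le E\min(1,e^{\beta Y_k(t)})+\mathfrak e$;*
2. *if $\xi\succeq\xi'\succeq\zeta-\delta e_0$, then $P(X> k)\le E\min(1,e^{\beta Y_k(t)})+\mathfrak e$.*

*Proof.* (1) Run $(\xi,\xi',\zeta)$ in the ordered coupling. By (T1), it suffices to work until one of them leaves $I^n$. Add two independent rate-one Poisson clocks at each bond of the ring. Call all of this the *background*. The number of discrepancies between $\xi$ and $\xi'$ at $k$ is $d_k=Y_k-Y_{k-1}\ge0$.

We construct $X(\cdot)$ from the background and independent coins. Fix a bond $(k,k+1)$ and a type $F$, and evaluate $F^\pm$ at $(\zeta_k,\zeta_{k+1})$. Write $\lambda_1^\pm$ as telescoping sums of $\delta$-differences. Since $\xi\preceq\xi'\preceq\zeta$, property (C) gives
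$$\lambda_1^+\le F^+\sum_{i=0}^{d_k-1}e^{-\beta i},\qquad\lambda_1^-\ge F^-\sum_{i=0}^{d_{k+1}-1}e^{\beta i}.\tag{13}$$
By the table, $\zeta$ does the same thing in a $\lambda_1^\pm$ transition as it must do when $X$ makes a jump of that type and direction. We therefore use these rules.

* At a $\lambda_1^+$ transition, a particle at $k$ jumps right with probability $\alpha^+=\min(1,F^+/\lambda_1^+)$.
* At a $\lambda_1^-$ transition, a particle at $k+1$ jumps left with probability $\alpha^-=F^-/\lambda_1^-$.

It remains to supply extra right jumps at rate $\max(F^+-\lambda_1^+,0)$, and extra left jumps at rate $F^-$ when $d_{k+1}=0$. If such a jump must be accompanied by a move of $\zeta$, obtain it by thinning the other occurrences of that move. Otherwise obtain it by thinning an auxiliary clock. By (5), enough rate is available in both cases. These background events do not change $Y$. The pair $(\zeta,X)$ now has the correct transition rates.

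Let $\Pi_k(s)=P(X(s)\le k\mid\text{background})$. We claim that $\Pi_k(s)\le e^{\beta Y_k(s)}$ for all $k$. This holds at time zero, because $Y_k(0)\ge0$ for $k\ge0$. We check that each event at the bond $(k,k+1)$ preserves it.

*A $\lambda_1^+$ transition* lowers $Y_k$ by one. It replaces $\Pi_k$ by
$$(1-\alpha^+)\Pi_k+\alpha^+\Pi_{k-1}\le e^{\beta Y_k}\big(1-\alpha^+(1-e^{-\beta d_k})\big)\le e^{\beta(Y_k-1)},$$
because (13) gives $\alpha^+\ge(1-e^{-\beta})/(1-e^{-\beta d_k})$.

*A $\lambda_1^-$ transition* raises $Y_k$ by one. It replaces $\Pi_k$ by
$$(1-\alpha^-)\Pi_k+\alpha^-\Pi_{k+1}\le e^{\beta Y_k}\big(1+\alpha^-(e^{\beta d_{k+1}}-1)\big)\le e^{\beta(Y_k+1)},$$
because (13) gives $\alpha^-\le(e^\beta-1)/(e^{\beta d_{k+1}}-1)$.

*Extra right jumps* only decrease $\Pi_k$. *Extra left jumps* replace $\Pi_k$ by a convex combination of $\Pi_k$ and $\Pi_{k+1}$, at a time when $Y_{k+1}=Y_k$. This proves the claim, and hence (1).

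(2) Apply (1) after the transformation $\tilde\omega_k=-\omega_{-k}$. It reverses the order and replaces $F(m,m')$ by $F(-m',-m)$, which preserves (5) and (C). It sends $X$ to $-X$, and $\tilde h_{-k-1}=h_k-\omega_0(0)$. Since $\xi_0=\xi'_0$, we have $\tilde Y_{-k-1}=Y_k$. ∎

### 5.3 Upper bounds

Fix $\rho-\kappa/4\le a\le a'\le\rho+\kappa/4$. Let $\zeta$ be any random initial state such that $\zeta$ and $\zeta-\delta e_0$ are admissible and
$$\omega^a_k\le\zeta_k\le\omega_k^{a'}\qquad(k\notin n\mathbb Z).\tag{14}$$
For $1\le u\le C_0T$, put $\varepsilon=u/(C_1T)$, where $C_1\ge\max(4C_0/\kappa,\sup|j''|)$ and the supremum is over $[\rho-\kappa,\rho+\kappa]$. We claim that
$$\begin{aligned}P(X\le x_a-u)&\le KT^2u^{-4}\big(\Psi(a)+\Psi(a-\varepsilon)+u\big),\\ P(X>x_{a'}+u+1)&\le KT^2u^{-4}\big(\Psi(a')+\Psi(a'+\varepsilon)+u\big).\end{aligned}\tag{15}$$

For the first inequality, let $\xi$ and $\xi'$ be $\omega^{a-\varepsilon}$ and $\omega^a$, with their values at $0$ replaced by $\zeta_0$. Put $k=\lfloor x_a-u\rfloor$. By Taylor's theorem,
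$$m_*:=R\big(T(j(a-\varepsilon)-j(a))+k\varepsilon\big)\le-R\varepsilon u/2.$$
By (6), (12) and (T2),
$$E(\delta Y_k(t)-m_*)^2\le K(\Psi(a)+\Psi(a-\varepsilon)+u).$$
Chebyshev's inequality therefore bounds $P(\delta Y_k(t)>-R\varepsilon u/4)$ by the right side of (15). On the complementary event,
$$e^{\beta Y_k(t)}\le e^{-c\varepsilon u}\le C(\varepsilon u)^{-2}\le CT^2u^{-4}.$$
Lemma 10(1) now gives the first inequality. Its error $\mathfrak e$ is absorbed because $T^2u^{-3}\ge c/T$.

The second inequality follows in the same way from Lemma 10(2). Use $\omega^{a'+\varepsilon}$ and $\omega^{a'}$, with value $\zeta_0-\delta$ at $0$, and take $k=\lceil x_{a'}+u\rceil$.

We next bound $\Psi$. Since $\Psi\le CT$, we can fix a constant $C_2$ with $C_2T\kappa/4>\sup\Psi+1$. Choose $a_*$ that comes within $1$ of
$$\sup_{|a-\rho|\le\kappa/2}\big(\Psi(a)-C_2T|a-\rho|\big).$$
Then $|a_*-\rho|\le\kappa/4$ and $\Psi(a_*\pm\varepsilon)\le\Psi(a_*)+Cu$. Apply (15) with $a=a'=a_*$ and $\zeta=\omega^{a_*}$. Integrating over $u\ge u_0$ and using (10), we get
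$$\Psi(a_*)\le u_0+C+KT^2\big(\Psi(a_*)u_0^{-3}+u_0^{-2}\big).$$
The choice $u_0=(2KT^2)^{1/3}$ yields $\Psi(a_*)\le KT^{2/3}$. Therefore
$$\Psi(a)\le KT^{2/3}+C_2T|a-\rho|\qquad(|a-\rho|\le\kappa/2).$$

Insert this bound into (15). For every $\zeta$ satisfying (14) with $a=\rho$ and $a'\le\rho+T^{-1/3}$, we obtain
$$P(|X-x_\rho|\ge u)\le KT^2u^{-3}\qquad(u>0).\tag{16}$$
Here we used $|x_{a'}-x_\rho|\le CT^{2/3}$. The bound is trivial for $u\le CT^{2/3}$, and follows from (10) for $u\ge C_0T$.

In particular, $E|X^\rho-x_\rho|\le KT^{2/3}$ and $E(X^\rho-x_\rho)^2\le KT^{4/3}$. With Lemma 9, this proves both upper bounds of Proposition 8.

### 5.4 Lower bounds

Put $y_0=\lfloor x_\rho\rfloor$, and let $H(\zeta)$ be the mean of $h_{y_0}(t)$ given the initial state $\zeta$. Take an integer $W\in[T^{2/3},T]$, to be chosen, and put $\varepsilon=(RW)^{-1/2}$. By (6) and $j''(\rho)>0$,
$$EH(\omega^{\rho+\varepsilon})-EH(\omega^\rho)\ge cRT\varepsilon^2=cT/W.\tag{17}$$
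Let $\xi$ equal $\omega^{\rho+\varepsilon}$ on $[-W,W]$ and $\omega^\rho$ on the rest of the ring. We show that $\xi$ already produces half of this gain.

For $y\in(-n/2,n/2]$ with $|y|>W$, let $\Delta_y$ be the maximum of $|H(\zeta)-H(\zeta-\delta e_y)|$ over all $\zeta$ such that:

* $\zeta$ and $\zeta-\delta e_y$ are admissible;
* $\omega^\rho_k\le\zeta_k\le\omega_k^{\rho+\varepsilon}$ for all $k\not\equiv y \bmod n$.

Note that $\Delta_y$ does not depend on $U_y$.

A discrepancy started at $y$, with displacement $X$ satisfying $|X|\le n/4$, changes $h_{y_0}(t)$ by
$$\delta(\mathbf 1\{y+X>y_0\}-\mathbf 1\{y>0\}).$$
This vanishes unless $|X-y_0|\ge|y|$. Apply (16), translated by $y$, to a maximizing $\zeta$. We get $E\Delta_y\le KT^2|y|^{-3}+\mathfrak e$.

Now pass from $\omega^{\rho+\varepsilon}$ to $\xi$ by removing discrepancies one at a time. Integrating first over $U_y$ and using (9),
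$$|EH(\omega^{\rho+\varepsilon})-EH(\xi)|\le\sum_{|y|>W}E[(\omega_y^{\rho+\varepsilon}-\omega_y^\rho)\Delta_y]\le K\varepsilon T^2W^{-2}\le KT^2W^{-5/2}.$$
Choose $W=\lceil K_1T^{2/3}\rceil$, with $K_1$ a large enough power of $R$. The last bound is then at most half of the right side of (17). Hence
$$EH(\xi)-EH(\omega^\rho)\ge cT/W.$$

The law of $\xi$ is within $\mathfrak e$ of a product measure whose density $\Phi$ with respect to $\nu^{\otimes n}$ satisfies
$$E\Phi^2=\Big(\frac{M(2\theta)}{M(\theta)^2}\Big)^{R(2W+1)}\le e^{C\varepsilon^2RW}\le C,\qquad\theta=\theta(\rho+\varepsilon).$$
Therefore
$$cT/W\le\operatorname{Cov}(\Phi,h^\rho_{y_0}(t))+\mathfrak e\le C\big(\operatorname{Var}h^\rho_{y_0}(t)\big)^{1/2}+\mathfrak e.$$
This gives $\operatorname{Var}h^\rho_{y_0}(t)\ge T^{2/3}/K$.

Finally, Lemma 9 and Cauchy–Schwarz give
$$T^{2/3}/K\le E[\sigma_\rho|X^\rho-x_\rho|]\le K\,E[\sigma_\rho(X^\rho-x_\rho)^2]^{1/2},$$
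where $\sigma_\rho=\sigma_\rho(\omega_0^\rho)$. By Lemma 9 again, this is the second lower bound. Proposition 8 is proved. ∎

## 6. Proof of Theorem 1

We apply Proposition 7 to two pairs of linear functions. Truncating them at $\pm N^2$ changes $\mathcal V$ and $\mathcal V'$ negligibly, so the proposition applies.

**The current.** Take $f_0,f_1$ from (11), with $y=\lfloor VT\rfloor$. As in the proof of Lemma 9,
$$\mathcal V'=2\operatorname{Var}h^\rho_y(t)+o(1),\qquad\mathcal V=2\operatorname{Var}h_{Ry}(t)+o(1).$$
The second height belongs to the original process, and by Lemma 3 its variance may be computed on $\mathbb Z$.

The difference $h_{Ry}(t)-h_{\lfloor Vt\rfloor}(t)$ is a sum of at most $R$ occupation variables, so its variance is $O(R)$. Propositions 7 and 8 show that $\operatorname{Var}h_{\lfloor Vt\rfloor}(t)$ is within a factor $K$ of $t^{2/3}$.

**The diffusivity.** Take
$$f_0=\sum_k\cos\frac{2\pi k}n\;\omega_k,\qquad f_1=\sum_k\cos\frac{2\pi(k-VT)}n\;\omega_k.$$
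Translation invariance and approximate stationarity give
$$\mathcal V'=n\sum_kS_\rho(k)\Big(1-\cos\frac{2\pi(k-VT)}n\Big)+\mathfrak e.$$
Expand the cosine. By (1) for the block process, $\sum_k|S_\rho(k)||k-VT|^4\le Kt^{10}=o(n^2)$. Hence
$$\frac n{2\pi^2}\mathcal V'=\sum_k(k-x_\rho)^2S_\rho(k)+o(1).$$

For the original process, let $\tilde f_0=\sum_x\cos(2\pi x/N)\eta_x$ and $\tilde f_1=\sum_x\cos(2\pi(x-Vt)/N)\eta_x$. The same computation, with (1) and Lemma 3, gives
$$\frac N{2\pi^2}E\big(\tilde f_1(\eta(t))-\tilde f_0(\eta(0))\big)^2=\chi(\rho)\,tD(t)+o(1).$$
Each $f_i-\tilde f_i$ has mean zero, and its coefficients are at most $2\pi R/N$ in absolute value. So $N\,E(f_i-\tilde f_i)^2\le CR^2$. Propositions 7 and 8 now show that $tD(t)$ is within a factor $K$ of $t^{4/3}$.

Since $K\le(\log t)^C$ for large $t$, Theorem 1 follows. ∎

## 7. Proof of Corollary 2

**Invariance, moments and flux.** In case 1, (H1) is trivial, and (H2) is the divergence condition of [QV3] summed around the ring.

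In cases 2 and 3, the standard invariant marginals satisfy
$$\mu(m+1)g(m+1)=\phi\,\mu(m)$$
for a fugacity $\phi=\phi(\rho)$. Their invariance on rings is the usual telescoping computation; see [BRSS, BKS1]. Either $g$ is bounded or $\mu$ has all exponential moments, so (H1) holds.

In case 2, $j$ is a nonzero multiple of the analytic function $\phi(\rho)$. If this function is affine, then it is proportional to $\rho$, which forces Poisson marginals and linear $g$. In case 3, $j=\phi+\phi^{-1}$ is an analytic, even, nonconstant function of $\rho$. In both cases the zeros of $j''$ are therefore isolated.

**A Poincaré inequality with long jumps.** It remains to check (H3). In all three cases $\mu$ is log-concave. We use Efron's theorem [E]: the joint law of independent log-concave integer variables, conditioned on their sum, is stochastically increasing in that sum. By Strassen's theorem, the laws for consecutive sums can then be coupled so that they differ by one unit at one site.

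Restrict $\mu$ to $[-\ell,\ell]$, and let $\pi$ be the resulting product law on $B$, conditioned on the total mass. We claim that
$$\operatorname{Var}_\pi u\le C\ell^2\sum_{x<y}\sum_\zeta\min\{\pi(\zeta+e_x),\pi(\zeta+e_y)\}\,\big(u(\zeta+e_x)-u(\zeta+e_y)\big)^2.\tag{18}$$

To prove this, decompose the variance by revealing the coordinates in order. Given the earlier coordinates, the law $\lambda$ of $\eta_x$ is log-concave on at most $2\ell+1$ points. So
$$\lambda(-\infty,m]\cdot\lambda[m+1,\infty)\le C\ell\min\{\lambda(m),\lambda(m+1)\}.$$
By Cauchy–Schwarz, every function $G$ then satisfies
$$\operatorname{Var}_\lambda G\le C\ell^2\sum_m\min\{\lambda(m),\lambda(m+1)\}(G(m+1)-G(m))^2.$$
Take $G(m)$ to be the conditional mean of $u$ given the earlier coordinates and $\eta_x=m$. Efron's coupling writes $G(m+1)-G(m)$ as an average of differences $u(\zeta+e_x)-u(\zeta+e_y)$ with $y>x$. The coupling gives each pair at most the smaller of its two marginal probabilities. Jensen's inequality now yields (18).

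The restriction to $[-\ell,\ell]$ costs at most $e^{-c\ell}\|u\|_\infty^2$ in (H3). Let $w=\mu^{\otimes N}$. After averaging (18), it suffices to bound, for each pair $x,y\in B$,
$$\sum_\zeta\min\{w(\zeta+e_x),w(\zeta+e_y)\}\big(u(\zeta+e_x)-u(\zeta+e_y)\big)^2\tag{19}$$
by $\ell^C\sum_{\operatorname{dist}(i,B)\le\ell}\mathcal E_i(u)$.

**Reduction to allowed moves.** In each case we apply Cauchy–Schwarz along a path of $O(\ell)$ steps that stays within bounded distance of $B$.

*Case 1.* The exchange of $x$ and $y$ is a product of $O(\ell)$ exchanges at the distances given by coercivity. Each exchange preserves $w$. Its mean squared increment is bounded by a constant times the nearby terms $\mathcal E_i(u)$.

*Case 2.* If $i\to i'$ is an allowed jump, the edge between $\zeta+e_i$ and $\zeta+e_{i'}$ has weight at least $c\,w(\zeta)$ in the Dirichlet form. Also $w(\zeta+e_x)\le\phi\,w(\zeta)/g(1)$. Move the extra particle from $x$ to $y$ along such edges.

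*Case 3.* For any configuration $\xi$, both edges $\{\xi+e_i,\xi+e_{i+1}\}$ and $\{\xi-e_i,\xi-e_{i+1}\}$ have weight at least $c\,w(\xi)$. Put $\zeta'=\zeta+e_x+e_y$. Since $w(\zeta+e_x)w(\zeta+e_y)=w(\zeta)w(\zeta')$, the minimum in (19) is at most $w(\zeta)+w(\zeta')$. Use the path $(\zeta+e_i)_{x\le i\le y}$ for the first term and the path $(\zeta'-e_i)_{x\le i\le y}$ for the second.

This proves (H3) in all three cases. ∎
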